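\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amsthm, amsmath, amsfonts, amssymb, mathtools}
\usepackage{url, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{definition}[theorem]{\bfseries Definition}
\newtheorem{remark}[theorem]{\bfseries Remark}
\newtheorem{conjecture}[theorem]{\bfseries Conjecture}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bY}{\boldsymbol{Y}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title{The linear independence of many polylogarithm values\\ and Dirichlet $L$-values}
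\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $z\notin\{0\}\cup[1,\infty)$ belong to a number field $K$ of degree $g$.
We prove that $\Li_1(z),\ldots,\Li_s(z)$ span a $K$-vector space of dimension at least $0.16\,(s/(g\log s))^{2/3}$ for all large $s$.
We obtain a bound of the same order for the non-critical $L$-values of every non-principal Dirichlet character, and in particular for Catalan's constant and its relatives $\beta(4),\beta(6),\ldots$.
The best bounds in the literature, due to Fischler and to Mistiaen, have order $(s/\log s)^{1/2}$.
The proof uses a determinant built from many dilations of one function.
\end{abstract}

\section{Introduction}

The values of the Riemann zeta function belong to two larger families of classical constants,
\[
\Li_k(z):=\sum_{m=1}^{\infty}\frac{z^m}{m^k}
\qquad\text{and}\qquad
L(k,\chi):=\sum_{m=1}^{\infty}\frac{\chi(m)}{m^k}.
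\]
Here $z$ is an algebraic number and $\chi$ is a Dirichlet character.
We use the principal branch of $\Li_k$ on $\bbC\setminus[1,\infty)$.
If $\chi(-1)=(-1)^k$, then $L(k,\chi)$ is an algebraic multiple of $\pi^k$.
The remaining values are called \emph{non-critical}, and they play the role of the odd zeta values.
The first examples are $\beta(2k):=L(2k,\chi_{-4})$, where $\beta(2)$ is Catalan's constant.
The following is part of the folklore on these numbers.

\begin{conjecture}\label{conj}
For a non-principal character $\chi$, the number $1$ and the non-critical values $L(k,\chi)$ are linearly independent over $\overline{\bbQ}$.
The same holds for $1,\Li_1(z),\Li_2(z),\ldots$ when $z$ is algebraic and $0<|z|<1$.
\end{conjecture}

Results on individual values are confined to small weights, unless $z$ is very close to $0$.
Ap\'ery \cite{Apery} proved that $\zeta(3)$ is irrational.
In 2026, determinants led to the irrationality of $\zeta(5)$ (Fauzan \cite{Fauzan}; see also Davidson \cite{Davidson}) and of $\beta(2)$ (OpenAI \cite{OAI}), and to the following theorem.

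\begin{theorem}[Lai \cite{Lai}, 2026]\label{thm_Lai}
There is no nontrivial $\bbQ$-linear relation among $1$, $\zeta(3)$ and $\zeta(4)$.
\end{theorem}

For large weights one bounds the dimension of a span.
The logarithmic bound of Rivoal \cite{Rivoal2000} and Ball--Rivoal \cite{BR} for odd zeta values was carried over to polylogarithms by Rivoal \cite{Rivoal2003} and Marcovecchio \cite{Marcovecchio}, to the values $\beta(2k)$ by Rivoal--Zudilin \cite{RZ}, and to all characters by Nishimoto \cite{Nishimoto}.
Fischler replaced the logarithm by a power, both for odd zeta values and for polylogarithms.

\begin{theorem}[Fischler \cite{Fischler2026}]
Let $z\ne0,1$ be algebraic with $|z|\le1$. Then, as $s\to\infty$,
\[
\dim_{\bbQ(z)}\Span_{\bbQ(z)}\{1,\Li_1(z),\ldots,\Li_s(z)\}\gg_z\sqrt{s/\log s}.
\]
\end{theorem}

Mistiaen \cite{Mistiaen} extended this method to characters whose conductor is not divisible by $4$, which leaves out $\beta$.
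The weaker problem of counting irrational values is studied in \cite{FSZ,Fischler2020,KT,FLSZ}.

This paper began as an attempt to pass from Theorem \ref{thm_Lai} to the linear independence of $1$, $\zeta(3)$ and $\zeta(5)$, or to a positive proportion in Conjecture \ref{conj}.
It achieves neither.
What we prove is that the exponent $1/2$ can be raised to $2/3$ in both families of Conjecture \ref{conj}.

\begin{theorem}\label{thm_main}
Let $K\subset\bbC$ be a number field of degree $g$.
\begin{enumerate}
\item[\textup{(1)}] Let $z\in K$ with $z\notin\{0\}\cup[1,\infty)$. For all sufficiently large $s$,
\[
\dim_K\Span_K\{\Li_1(z),\ldots,\Li_s(z)\}\ge0.16\left(\frac{s}{g\log s}\right)^{2/3}.
\]
\item[\textup{(2)}] Let $\chi$ be a non-principal Dirichlet character modulo $q$ with values in $K$. For all sufficiently large $s$,
\[
\dim_K\Span_K\{L(k,\chi)\mid 2\le k\le s,\ \chi(-1)\ne(-1)^k\}\ge0.16\left(\frac{s}{g\sqrt q\,\log s}\right)^{2/3}.
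\]
\end{enumerate}
\end{theorem}

For example, if $s$ is even and large, at least $0.1\,(s/\log s)^{2/3}$ of the numbers $\beta(2),\beta(4),\ldots,\beta(s)$ are linearly independent over $\bbQ$.

Here is where the exponent comes from.
We use a matrix of linear forms with $N\approx sn/2$ rows, where $n\to\infty$.
Its rows are derivatives of holomorphic functions at $n$ integers, so a determinant containing all of them gains a factor $e^{-cN^2}$.
If the constants span a space of dimension $d$, each row splits into $d$ rows with entries in $K$.
We therefore need about $dN$ columns.
Differentiating up to $M$ times gives about $sM$ columns of logarithmic height $M\log s$.
This forces $M\approx dn$ and leads to $d^2\gg s/\log s$.
However, the dilations $w\mapsto Dw$ of the holomorphic functions, for integers $D\ll M/n$, give further columns of the same height and \emph{with the same constants}.
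There are now about $sM^2/n$ columns.
Thus $M\approx\sqrt d\,n$ is enough, and we obtain $d^{3/2}\gg s/\log s$.

Several ingredients come from earlier work.
The closest is Fischler's paper \cite{Fischler2026}, from which we take the use of high derivatives of mixed Pad\'e-type forms (compare \cite{FR}) and the small denominators of these derivatives.
Dilations were used to eliminate zeta values by Zudilin \cite{Zudilin2018}, Sprang \cite{Sprang} and Fischler--Sprang--Zudilin \cite{FSZ}; here they serve to supply columns.
Comparing arithmetic and real estimates for one large determinant is the plan of \cite{Fauzan,Lai}, and our real estimate is Laurent's argument for interpolation determinants \cite{Laurent}.
The nonvanishing proof is a Wronskian argument in the tradition of Shidlovsky's lemma \cite{BB}.
Apart from standard complex analysis, the only result used without proof is the prime number theorem.

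In Section \ref{sec_2} we construct the matrices.
In Section \ref{sec_3} we show that one of their maximal minors $J_n$ is nonzero.
In Section \ref{sec_4} we bound the denominators prime by prime, and in Section \ref{sec_5} we sum these bounds to bound the norm of $J_n$ from below.
In Section \ref{sec_6} we bound this norm from above and deduce Theorem \ref{thm_main}.

\section{Rational functions and determinants}\label{sec_2}

We treat the two parts of Theorem \ref{thm_main} together, with the following data:
\[
\begin{array}{llllll}
\text{Case (1):}& a(m)=1, & q=1, & z\text{ as given}, & \Gamma=(0,1), & \kappa=1;\\[2pt]
\text{Case (2):}& a(m)=\chi(m), & q\text{ as given}, & z=1, & \Gamma=(0,\infty), & \kappa=2.
\end{array}
\]
Write $\bi:=\sqrt{-1}$ and $\theta:=x\,\rd/\rd x$, so that $\binom{\theta}{j}=\frac{x^j}{j!}\frac{\rd^j}{\rd x^j}$.
The constants $C_1,C_2,\ldots\ge1$ depend only on $a$ and $z$.
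The integer $s\ge2$ is fixed until the last step of the proof.
In estimates with $n\to\infty$, the symbols $O$ and $o$ may depend on everything except $n$.

Since $a$ has period $q$, we can write $a(m)=\sum_{\omega}c_\omega\omega^m$, where $\omega$ runs over a set of $q$th roots of unity and the $c_\omega$ are nonzero algebraic numbers.
Define rational functions in $K(x)$ by
\begin{equation}\label{def_f}
f(x):=\sum_{m=1}^{\infty}a(m)x^m=\sum_\omega\frac{c_\omega\,\omega x}{1-\omega x},
\qquad
f_j(x):=\binom{\theta}{j}f(x)=\sum_\omega\frac{c_\omega(\omega x)^j}{(1-\omega x)^{j+1}}\quad(j\ge1),
\end{equation}
and put $f_0:=f$.
In Case (2), $\omega=1$ does not occur, and $f(1/x)=-\chi(-1)f(x)$.
In both cases $|1-\omega zy|/(1+y)$ is bounded below by a positive constant for $y\in\Gamma$. Hence
\begin{equation}\label{eq_fbound}
|f_j(zy)|\le C_1^{\,j}\min(y^j,y^{-1})\qquad(y\in\Gamma,\ j\ge1).
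\end{equation}

For $x$ near $z$, put $L_0:=\kappa f$ and
\[
L_t(x):=\frac1{(t-1)!}\int_\Gamma f(xy)(-\log y)^{t-1}\,\rd^*y\quad(t\ge1),
\qquad\text{where }\ \rd^*y:=\sgn(1-y)\frac{\rd y}{y}.
\]
Integration by parts gives $\theta L_t=L_{t-1}$.
In Case (1) we have $L_t(z)=\Li_t(z)$.
In Case (2) the substitution $y\mapsto1/y$ on $(1,\infty)$ gives
\begin{equation}\label{eq_parity}
L_t(1)=\big(1-\chi(-1)(-1)^t\big)L(t,\chi).
\end{equation}
Let
\[
V:=\Span_K\{1,L_1(z),\ldots,L_s(z)\},\qquad d:=\dim_KV.
\]
Fix a basis $\xi_0,\ldots,\xi_{d-1}$ of $V$ with $\xi_0=1$, and let $\lambda_0,\ldots,\lambda_{d-1}\colon V\to K$ be the coordinate maps.
Our parameters are
\begin{equation}\label{def_par}
\ell:=\lceil s/2\rceil,\quad B:=\lfloor\sqrt{2d/q}\rfloor+2,\quad \mathcal D:=\{q,2q,\ldots,Bq\},\quad N:=\ell n,\quad M:=3qBn.
\end{equation}
Note that $2\ell-1\le s$ and
\begin{equation}\label{eq_B}
qB(B-1)/2>d.
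\end{equation}

\begin{definition}
A \emph{row index} is a pair of integers $(i,k)$ with $0\le i<\ell$ and $n\le k<2n$.
A \emph{column index} is a triple of integers $(D,r,j)$ with $D\in\mathcal D$, $0\le r<\ell$ and $3Dn<j\le M$.
For each column index, define
\begin{equation}\label{def_h}
h_{D,r,j}(w):=\int_\Gamma f_j(zy)\,y^{-Dw}(-\log y)^r\,\rd^*y.
\end{equation}
By \eqref{eq_fbound}, this function is holomorphic in the strip $-1<D\operatorname{Re}w<j$.
Let $\bA$ be the matrix with $N$ rows and entries $h_{D,r,j}^{(i)}(k)$.
\end{definition}

\begin{lemma}\label{lem_entry}
We have
\begin{align}
h_{D,r,j}^{(i)}(k)&=D^i(i+r)!\,\binom{\theta}{j}\big(x^{Dk}L_{i+r+1}\big)\Big|_{x=z}\label{eq_entry1}\\
&=D^i(i+r)!\,z^{Dk}\sum_{b=1}^{j}\binom{Dk}{j-b}\binom{\theta}{b}L_{i+r+1}\Big|_{x=z}.\label{eq_entry2}
\end{align}
\end{lemma}

\begin{proof}
Put $c=Dk$. Since $q\mid c$,
\[
x^cf(xy)=y^{-c}\Big(f(xy)-\sum_{m=1}^{c}a(m)(xy)^m\Big).
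\]
Since $c<j$, the operator $\binom{\theta}{j}$ sends the right-hand side to $y^{-c}f_j(xy)$.
Multiplying by $D^i(-\log y)^{i+r}$ and integrating gives \eqref{eq_entry1}.
Leibniz's rule gives \eqref{eq_entry2}; the term $b=0$ is absent because $c<j$.
\end{proof}

For integers $0\le u<b$, let $\Pi_{u,b}(T):=\prod_{u<m<b}(T/m-1)\in\bbQ[T]$.

\begin{lemma}\label{lem_red}
Let $\Lambda_0,\ldots,\Lambda_s$ be holomorphic functions with $\theta\Lambda_t=\Lambda_{t-1}$, and put $U=\sum_{t=1}^s\Lambda_tT^{t-1}$.
Then, for every $b\ge1$,
\begin{equation}\label{eq_red}
\binom{\theta}{b}U\equiv\frac{T\,\Pi_{0,b}(T)}{b}\,U+\sum_{u=0}^{b-1}\frac{\Pi_{u,b}(T)}{b}\binom{\theta}{u}\Lambda_0\pmod{T^s}.
\end{equation}
\end{lemma}

\begin{proof}
The case $b=1$ reads $\theta U\equiv TU+\Lambda_0$, which is the hypothesis.
It implies
\[
(b+1)\binom{\theta}{b+1}U=\binom{\theta}{b}(\theta-b)U\equiv\Big(\frac Tb-1\Big)\,b\binom{\theta}{b}U+\binom{\theta}{b}\Lambda_0,
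\]
and the lemma follows by induction.
\end{proof}

As $f_u(z)\in K$, the two lemmas show that the entries of $\bA$ lie in $V$.
Applying $\lambda_\nu$ to each entry gives a matrix $\bA_\nu$ over $K$, and
\begin{equation}\label{eq_split}
\bA=\bA_0+\xi_1\bA_1+\cdots+\xi_{d-1}\bA_{d-1}.
\end{equation}
For $0\le\nu<d$, define holomorphic functions $L_0^{[\nu]},\ldots,L_s^{[\nu]}$ near $z$ by
\[
L_0^{[\nu]}=\delta_{\nu,0}\,\kappa f,\qquad \theta L_t^{[\nu]}=L_{t-1}^{[\nu]},\qquad L_t^{[\nu]}(z)=\lambda_\nu(L_t(z))\quad(1\le t\le s),
\]
where $\delta_{\nu,0}$ is Kronecker's symbol.

\begin{lemma}\label{lem_coord}
The entries of $\bA_\nu$ are given by the right-hand sides of \eqref{eq_entry1} and \eqref{eq_entry2}, with $L_{i+r+1}^{[\nu]}$ in place of $L_{i+r+1}$.
\end{lemma}

\begin{proof}
Evaluate \eqref{eq_red} at $x=z$, once for $\Lambda_t=L_t$ and once for $\Lambda_t=L_t^{[\nu]}$.
Since $\lambda_\nu(1)=\delta_{\nu,0}$, the map $\lambda_\nu$ carries the first right-hand side to the second.
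Now use \eqref{eq_entry2}.
\end{proof}

\begin{definition}
Among the rows of $\bA_1,\ldots,\bA_{d-1}$, choose a basis of the space which they span.
Let $\widetilde{\bA}$ consist of the $N$ rows of $\bA_0$ followed by these chosen rows.
The number $N'$ of its rows satisfies $N\le N'\le dN$.
Our determinants are the $N'\times N'$ minors of $\widetilde{\bA}$.
\end{definition}

\section{Nonvanishing of the determinants}\label{sec_3}

We know nothing about the maps $\lambda_1,\ldots,\lambda_{d-1}$.
What distinguishes $\bA_0$ is that the functions $L_t^{[0]}$ are singular at the poles of $f$, while the other $L_t^{[\nu]}$ are polynomials in $\log x$.

\begin{proposition}\label{prop_nonva}
For all sufficiently large $n$, the rows of $\widetilde{\bA}$ are linearly independent.
\end{proposition}

\begin{proof}
Suppose that they are dependent.
Then there is a linear relation among the rows of $\bA_0,\ldots,\bA_{d-1}$, with coefficients $\gamma_{\nu,i,k}$, in which some $\gamma_{0,i,k}$ is nonzero.
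Put $G_{\nu,i}(X)=\sum_k\gamma_{\nu,i,k}X^k$.
These polynomials have degree less than $2n$, and
\begin{equation}\label{eq_G}
(G_{0,0},\ldots,G_{0,\ell-1})\ne(0,\ldots,0).
\end{equation}
For $D\in\mathcal D$ and $0\le r<\ell$, consider
\[
S_{D,r}(x):=\sum_{\nu=0}^{d-1}\sum_{i=0}^{\ell-1}D^i(i+r)!\,G_{\nu,i}(x^D)\,L^{[\nu]}_{i+r+1}(x).
\]
By Lemma \ref{lem_coord}, its $j$th Taylor coefficient at $z$ vanishes for $3Dn<j\le M$.
So there is a polynomial $P_{D,r}$ with
\begin{equation}\label{eq_pade}
S_{D,r}(x)+P_{D,r}(x)=O\big((x-z)^{M+1}\big),\qquad \deg P_{D,r}\le3Dn.
\end{equation}
We will show that \eqref{eq_G} and \eqref{eq_pade} are incompatible for large $n$.

\smallskip
\textbf{Step 1: one differential system for all $D$.}
Write
\[
P_{D,r}(x)=\sum_{c=0}^{D-1}x^cP_{D,c,r}(x^D),\qquad f(x)=\sum_{c=0}^{D-1}x^cF_{D,c}(x^D),
\]
where the $P_{D,c,r}$ are polynomials.
As $q\mid D$, we have $F_{D,0}(X)=a(0)X/(1-X)$ and $F_{D,c}(X)=a(c)/(1-X)$ for $c\ge1$.
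Let $\vartheta:=X\,\rd/\rd X$.
Consider the following system, with unknowns $Y_{\nu,i}$ ($0\le\nu<d$, $0\le i<\ell$) and $Z_{D,c,r}$ ($D\in\mathcal D$, $0\le c<D$, $0\le r<\ell$):
\begin{equation}\label{eq_system}
\begin{aligned}
\vartheta Z_{D,c,r}&=\frac cDZ_{D,c,r}-\frac{r+1}{D}Z_{D,c,r+1}\qquad(\text{with }Z_{D,c,\ell}:=0),\\
\vartheta Y_{\nu,0}&=\delta_{\nu,0}\sum_{D\in\mathcal D}\frac{\kappa}{D}\sum_{c=0}^{D-1}F_{D,c}(X)Z_{D,c,0},\\
\vartheta Y_{\nu,i}&=iY_{\nu,i-1}\qquad(i\ge1).
\end{aligned}
\end{equation}
Its singularities lie in $\{0,1,\infty\}$, and its rank is
\[
\rho_0:=\ell\big(d+qB(B+1)/2\big).
\]
To a solution $\bY=(Y_{\nu,i},Z_{D,c,r})$, attach the function
\[
R(\bY):=\sum_{\nu,i}G_{\nu,i}Y_{\nu,i}+\sum_{D,c,r}P_{D,c,r}Z_{D,c,r}.
\]

Fix $D\in\mathcal D$ and $0\le m<\ell$.
Near $X=z^D$, let $x$ be the branch of $X^{1/D}$ with value $z$ at $z^D$, and fix a branch of $\log x$.
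Define $\bY^{D,m}$ by
\[
Y_{\nu,i}=D^i\sum_{r=0}^m\binom mr(-\log x)^{m-r}(i+r)!\,L^{[\nu]}_{i+r+1}(x),\qquad
Z_{D,c,r}=\binom mrx^c(-\log x)^{m-r}\quad(r\le m),
\]
with all other components equal to $0$.
This is a solution of \eqref{eq_system}.
Indeed, $\vartheta=\theta/D$, and the identity $(m-r)\binom mr=(r+1)\binom m{r+1}$ gives the first equation.
The same identity gives
\[
\theta Y_{\nu,i}=D^i\,i!\,(-\log x)^mL_i^{[\nu]}+D^i\sum_{r=1}^m\binom mr(-\log x)^{m-r}\big((i+r)!-r\,(i+r-1)!\big)L^{[\nu]}_{i+r}.
\]
The right-hand side is $D\,i\,Y_{\nu,i-1}$ if $i\ge1$, and $\delta_{\nu,0}\,\kappa f(x)(-\log x)^m$ if $i=0$, as required.
By \eqref{eq_pade},
\begin{equation}\label{eq_zero}
R(\bY^{D,m})=\sum_{r=0}^m\binom mr(-\log x)^{m-r}\big(S_{D,r}(x)+P_{D,r}(x)\big)=O\big((X-z^D)^{M}\big).
\end{equation}
This function is holomorphic at $z^D$, even when $z^D=1$.

\smallskip
\textbf{Step 2: independence of the remainders.}
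Fix $X_0\in\bbC^\times$.
We claim that the germs $R(\bY^{D,m})$, where $z^D=X_0$ and $0\le m<\ell$, are linearly independent over $\bbC$.

Let $\bY$ be a combination of the corresponding $\bY^{D,m}$ with coefficients not all zero.
Put $X=e^w$, so that $\vartheta=\rd/\rd w$. Then
\[
\varphi(w):=\frac{\rd Y_{0,0}}{\rd w}=\sum_{D}\phi_D(w)\,f(\eta_De^{w/D}),
\]
where $\eta_D^D=1$ and the $\phi_D$ are polynomials, not all zero.
The function $\varphi$ is meromorphic on $\bbC$.
Its poles are simple and lie in $2\pi\bi\bbZ$, because $q\mid D$.

Let $m_0\ge1$ be the order of vanishing of $f$ at $0$.
As $w\to-\infty$ along the real axis, $f(\eta_De^{w/D})$ is asymptotic to a nonzero multiple of $e^{m_0w/D}$.
Thus the largest $D$ with $\phi_D\ne0$ gives the dominant term.
It follows that $\varphi\not\equiv0$ and that $\varphi(w)\to0$.
Moreover, $\varphi$ has polynomial growth on the set of points at distance at least $1$ from $2\pi\bi\bbZ$.
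If $\varphi$ were entire, it would be a nonzero polynomial tending to $0$.
So $\varphi$ has a pole $w_0$, with residue $b_0\ne0$.

By \eqref{eq_system}, $Y_{0,i}(w)$ is the sum of $\int^w(w-w')^i\varphi(w')\,\rd w'$ and a polynomial.
All components of $\bY$ other than the $Y_{0,i}$ are entire in $w$.
Hence continuation once around $w_0$ changes $R(\bY)$ by
\[
2\pi\bi\,b_0\sum_{i=0}^{\ell-1}G_{0,i}(e^w)(w-w_0)^i.
\]
This is nonzero by \eqref{eq_G}, since the functions $w$ and $e^w$ are algebraically independent.
Therefore $R(\bY)\not\equiv0$, which proves the claim.

\smallskip
\textbf{Step 3: the Wronskian.}
As $\bY$ runs over all local solutions of \eqref{eq_system}, the functions $R(\bY)$ form a space of some dimension $\rho$, with $1\le\rho\le\rho_0$.
Take a basis $R_1,\ldots,R_\rho$, and put
\[
W:=\det\big(\vartheta^{u-1}R_v\big)_{1\le u,v\le\rho}\not\equiv0.
\]
The system \eqref{eq_system} is triangular, with diagonal entries $0$ and $c/D$.
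So all eigenvalues of its monodromy are $E$th roots of unity, where $E=\operatorname{lcm}\mathcal D$.
The same holds on the quotient space formed by the $R(\bY)$.
Thus $W^E$ is single-valued and holomorphic on $\bbC\setminus\{0,1\}$.

We next bound $W$ near the singularities, in sectors of bounded aperture.
In any solution, $Z_{D,c,r}$ is $X^{c/D}$ times a polynomial in $\log X$.
The functions $X^{c/D}F_{D,c}(X)$ are bounded at $0$ and at $\infty$, and have at most simple poles at $1$.
By integration, the $Y_{\nu,i}$ grow at most like a power of $|\log X|$ at $0$ and $\infty$, and like $|\log(X-1)|$ at $1$.
Also $\deg G_{\nu,i}<2n$ and $c/D+\deg P_{D,c,r}\le3n$.
Together with Cauchy's inequality for the derivatives, this shows that for some constant $C$, every entry of $W$ is
\[
O(|\log X|^C)\ \text{ at }0,\qquad O(|X|^{3n}|\log X|^C)\ \text{ at }\infty,\qquad O(|X-1|^{-\rho})\ \text{ at }1.
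\]
So $W^E$ is a rational function with no finite pole other than $1$.
Writing $\ord W:=E^{-1}\ord W^E$, we obtain
\begin{equation}\label{eq_upper}
\sum_{X_0\in\bbC}\ord_{X_0}W\le3n\rho.
\end{equation}

Now let $X_0\in\{1\}\cup\{z^D\mid D\in\mathcal D\}$, and put $\mu(X_0):=\ell\cdot\#\{D\in\mathcal D\mid z^D=X_0\}$.
A change of basis multiplies $W$ by a nonzero constant.
By Step 2, near $X_0$ we may use a basis that contains $\mu(X_0)$ of the functions \eqref{eq_zero}.
Their columns are $O(|X-X_0|^{M-\rho})$, and the other columns are $O(|X-X_0|^{-\rho})$.
Hence $\ord_{X_0}W\ge\mu(X_0)M-\rho^2$.
There are at most $B+1$ such points, and $\sum\mu(X_0)=B\ell$.
So \eqref{eq_upper} gives
\[
B\ell M-(B+1)\rho_0^2\le3n\rho_0.
\]
Inserting the values of $M$ and $\rho_0$, we get
\[
3n\ell\big(qB(B-1)/2-d\big)\le(B+1)\rho_0^2.
\]
The right-hand side does not depend on $n$.
By \eqref{eq_B}, this is false for large $n$.
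\end{proof}

From now on $n$ is large, and $J_n\in K^\times$ denotes a nonzero $N'\times N'$ minor of $\widetilde{\bA}$.

\section{\texorpdfstring{$p$}{p}-adic estimates for the determinants}\label{sec_4}

For a prime $p$, put
\[
e_p:=\sum_{t\ge1}\min\big(s,\lfloor M/p^t\rfloor\big),\qquad\text{and let}\qquad \Delta_n:=\prod_pp^{e_p}.
\]

\begin{lemma}\label{lem_padic}
For $0\le u<b\le M$, the coefficients of $1,T,\ldots,T^{s-1}$ in $\Pi_{u,b}(T)/b$ have $p$-adic order at least $-e_p$.
\end{lemma}

\begin{proof}
Each coefficient is a sum of terms $\pm1/(b\,m_1\cdots m_v)$ with $v\le s-1$ and $u<m_1<\cdots<m_v<b$.
The denominator is a product of at most $s$ \emph{distinct} integers in $[1,M]$.
At most $\min(s,\lfloor M/p^t\rfloor)$ of them are divisible by $p^t$.
Summing over $t$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem_den}
There are positive integers $C_2$, depending only on $a$ and $z$, and $Q$, independent of $n$, such that $(Q\,C_2^M\Delta_n)^{dN}J_n$ is an algebraic integer.
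\end{lemma}

\begin{proof}
Let $Q$ be a common denominator of the numbers $\lambda_\nu(L_t(z))$ with $0\le\nu<d$ and $1\le t\le s$.
By \eqref{def_f}, we can choose $C_2$ so that $C_2^Mz^c$ and $C_2^Mz^cf_u(z)$ are algebraic integers whenever $0\le c,u<M$.
By Lemmas \ref{lem_coord}, \ref{lem_red} and \ref{lem_padic}, the entries of $Q\,C_2^M\Delta_n\bA_\nu$ are then algebraic integers.
It remains to recall that $N'\le dN$.
\end{proof}

\section{Summation over primes}\label{sec_5}

Let $\mathrm{N}$ denote the norm from $K$ to $\bbQ$.

\begin{proposition}\label{prop_lower}
As $n\to\infty$,
\[
\log|\mathrm{N}(J_n)|\ge-g\,dNM(\log s+C_3)-o(n^2).
\]
\end{proposition}

\begin{proof}
We have $\min(s,\lfloor M/p^t\rfloor)=\#\{1\le m\le s\mid p^t\le M/m\}$.
The prime number theorem, in the form $\sum_{p^t\le x}\log p\sim x$, therefore gives
\[
\log\Delta_n=\sum_{m=1}^s\ \sum_{p^t\le M/m}\log p=\sum_{m=1}^s\frac Mm+o(n)\le M(\log s+1)+o(n).
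\]
The algebraic integer in Lemma \ref{lem_den} is nonzero, so its norm has absolute value at least $1$.
The proposition follows with $C_3=1+\log C_2$.
\end{proof}

\section{Real estimates for the determinants}\label{sec_6}

A crude bound suffices for the conjugates of $J_n$.

\begin{lemma}\label{lem_conj}
For every embedding $\sigma\colon K\to\bbC$ and every $\nu$, the entries of $\sigma(\bA_\nu)$ are $O(C_4^M)$.
Consequently,
\[
\log|\sigma(J_n)|\le dNM\log C_4+o(n^2).
\]
\end{lemma}

\begin{proof}
The absolute values of the coefficients of $\Pi_{u,b}(T)/b$ have sum at most $b^{-1}\prod_{0<m<b}(1+1/m)=1$.
The binomial coefficients in \eqref{eq_entry2} have sum at most $2^M$.
By \eqref{def_f}, the numbers $\sigma(z^c)$ and $\sigma(f_u(z))$ with $0\le c,u<M$ are at most exponential in $M$, with a base depending only on $a$ and $z$.
The numbers $\sigma(\lambda_\nu(L_t(z)))$ do not depend on $n$.
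So the first assertion follows from Lemmas \ref{lem_coord} and \ref{lem_red}.
For the second, expand the determinant and use $\log N'!=o(n^2)$.
\end{proof}

\begin{lemma}\label{lem_h}
For every column index $(D,r,j)$ and every $0\le i<\ell$, we have $h_{D,r,j}^{(i)}(w)=O(C_1^M)$ uniformly in the strip $0\le\operatorname{Re}w\le3n$.
\end{lemma}

\begin{proof}
In this strip $0\le D\operatorname{Re}w\le j-1$.
By \eqref{eq_fbound} and \eqref{def_h},
\[
\big|h_{D,r,j}^{(i)}(w)\big|\le D^iC_1^{\,j}\int_0^\infty\min(y,y^{-1})\,|\log y|^{i+r}\,\frac{\rd y}{y}=2D^i(i+r)!\,C_1^{\,j}.\qedhere
\]
\end{proof}

The next lemma contains the whole gain.

\begin{lemma}\label{lem_small}
With $C_5=\max(C_1,C_4)$, we have
\[
\log|J_n|\le-\frac{\log3}{2}N^2+dNM\log C_5+o(n^2).
\]
\end{lemma}

\begin{proof}
Every row of $\bA_1,\ldots,\bA_{d-1}$ is a linear combination of the last $N'-N$ rows of $\widetilde{\bA}$.
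By \eqref{eq_split}, $J_n$ is therefore unchanged if the rows of $\bA_0$ are replaced by those of $\bA$.

Put $w_1=3n/2$.
Let $\Phi(\tau)$ be the determinant obtained by further replacing each entry $h^{(i)}(k)$ in these $N$ rows, where $h=h_{D,r,j}$, by
\[
\tau^i\,h^{(i)}\big(w_1+\tau(k-w_1)\big).
\]
Then $\Phi(1)=J_n$.
Since $|k-w_1|\le n/2$, the argument of $h^{(i)}$ stays in the strip of Lemma \ref{lem_h} when $|\tau|\le3$.
So $\Phi$ is holomorphic on this closed disc, and Lemmas \ref{lem_conj} and \ref{lem_h} give
\begin{equation}\label{eq_max}
\log\max_{|\tau|=3}|\Phi(\tau)|\le dNM\log C_5+o(n^2).
\end{equation}

Write $h(w)=\sum_{m\ge0}b_m(w-w_1)^m$.
For small $\tau$, the first $N$ entries of the column belonging to $h$ form the vector
\[
\sum_{m\ge0}b_m\tau^m\boldsymbol v_m,\qquad\text{where }\ \boldsymbol v_m:=\Big(\frac{\rd^i}{\rd w^i}(w-w_1)^m\Big|_{w=k}\Big)_{(i,k)}.
\]
The vectors $\boldsymbol v_m$ are the same for all columns.
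Expand an $N\times N$ minor of the first $N$ rows multilinearly.
A nonzero term must use $N$ distinct values of $m$, so the minor vanishes at $\tau=0$ to order at least $0+1+\cdots+(N-1)$.
By Laplace expansion along the first $N$ rows, so does $\Phi$.
Schwarz's lemma now gives
\[
|\Phi(1)|\le3^{-N(N-1)/2}\max_{|\tau|=3}|\Phi(\tau)|,
\]
and we conclude by \eqref{eq_max}.
\end{proof}

Using Lemma \ref{lem_small} for the given embedding of $K$, and Lemma \ref{lem_conj} for the other $g-1$ embeddings, we obtain the following.

\begin{proposition}\label{prop_upper}
As $n\to\infty$,
\[
\log|\mathrm{N}(J_n)|\le-\frac{\log3}{2}N^2+g\,dNM\log C_5+o(n^2).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Compare Propositions \ref{prop_lower} and \ref{prop_upper}, divide by $Nn$, and let $n\to\infty$.
By \eqref{def_par},
\[
\frac{\log3}{2}\,\ell\le3g\,d\,qB\,(\log s+C_6),
\]
where $C_6=C_3+\log C_5$ does not depend on $s$.
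Since $\ell\ge s/2$ and $qB\le\sqrt{2qd}+2q$, for every $s\ge2$ we have
\begin{equation}\label{eq_final}
d\big(\sqrt{2qd}+2q\big)\ge\frac{\log3}{12}\cdot\frac{s}{g(\log s+C_6)}.
\end{equation}
Now let $s\to\infty$.
Then $d\to\infty$, and \eqref{eq_final} becomes
\[
d^{3/2}\ge\Big(\frac{\log3}{12\sqrt2}-o(1)\Big)\frac{s}{g\sqrt q\,\log s}.
\]
Here $\log3/(12\sqrt2)=0.0647\ldots>0.064=0.16^{3/2}$.
The spaces in Theorem \ref{thm_main} have dimension at least $d-2$, since we only omit the generator $1$ and, in Case (2), possibly $L(1,\chi)$; see \eqref{eq_parity}.
Both parts of the theorem follow.
\end{proof}

\begin{remark}
The constant $0.16$ has not been optimized.
The exponent is governed by the supply of columns, which is about $sM^2/n$ for logarithmic height $M\log s$.
To obtain a larger exponent in this way, one would need more holomorphic functions whose derivatives at the integers lie in $V$ and have small height.
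\end{remark}

\end{document}
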